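# Locally testable codes beyond the Gilbert–Varshamov bound from covering maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Codes with a constant-query local test are known to approach the Gilbert–Varshamov (GV) bound. We show that they can exceed it. For every prime power $r\ge64$ and $q=r^h$, $h\ge7$, we construct explicit linear $q$-ary codes of unbounded length with relative distance $\delta$ and rate at least $1-\delta-14/r$. They are locally testable with query complexity and soundness depending only on $q$. In particular, a gap $\varepsilon$ to the Singleton bound is attained over an alphabet of size $O(\varepsilon^{-7})$. The codes are supported on curves in étale coverings of affine space. The distance comes from the curves, and the test comes from hierarchical interpolation along lines that split in the covering.

## I. Introduction

Locally testable codes (LTCs) are codes for which closeness of a word to the code can be checked by reading a few of its symbols. Families with constant rate, relative distance and number of queries were constructed by Dinur et al. [5] and by Panteleev and Kalachev [21]. This leaves the question of which tradeoffs between rate and distance are compatible with local testing. Over large fields, algebraic geometric codes are better than random codes [24]. In this paper we ask whether a code with a constant-query test can be better than random as well.

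To our knowledge, all earlier constructions stop at the GV bound. Gopi et al. [11] approached it with binary LTCs, and their method gives a constant number of queries when applied to the codes of [5]. Kopparty et al. [15] approached the Singleton bound within $\varepsilon$, but over alphabets of size $\exp(\mathrm{poly}(1/\varepsilon))$. Algebraic Tanner codes with low-rate local codes were studied in [6], [16], and recently Gay and Jeronimo [9] and Li [19] obtained asymptotically good LTCs with a multiplication property. These works aim at positive rate and distance and do not claim to exceed the GV bound. For the usual expander codes, an upper bound that lies below the GV bound for $q\ge32$ appears in [8].

Our main result, Theorem VI.1, gives explicit constant-query LTCs with $R\ge1-\delta-14q^{-1/7}$ when $q$ is a large seventh power. The GV bound loses a term of order $1/\log q$, so for every fixed $\delta\in(0,1)$ these codes exceed it once $q$ is large.

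We start from an idea of Ballentine, Barg and Vlăduţ [1], which extends [2]. A tower of covering maps partitions the evaluation points into nested fibers, and a codeword can be recovered by interpolation one level at a time. We use this mechanism to recover symbols *outside* the code. A fixed tower of curves is placed in $\mathbb A^4$ and lifted to coverings of growing degree in which the rational axis-parallel lines split completely. Three levels of interpolation extend a word from the lifted curve to all the lifted lines, where it can be tested. Coverings of surfaces with split points were proposed for coding in [4]. Other borrowed ideas are credited where they are used.

## II. Definitions

Throughout, $k=\mathbb F_q$ has characteristic $p$, and $\operatorname{dist}$ is the Hamming distance. The degree of a function $k\to k$ is the degree of its interpolating polynomial.

**Definition II.1.** A linear code $\mathcal C\subset k^n$ is *locally testable with $w$ queries and soundness $\varkappa$* if there is a randomized test that reads at most $w$ symbols of $y\in k^n$, always accepts codewords, and rejects $y$ with probability at least $\varkappa\operatorname{dist}(y,\mathcal C)/n$.

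Let $H_2$ be the binary entropy function. The rate given by the GV bound at relative distance $\delta$ is
$$R_{\rm GV}(\delta)=1-\delta\log_q(q-1)-\frac{H_2(\delta)}{\log_2q}\le1-\delta-\frac{H_2(\delta)}{\log_2q}+\frac1q\qquad(q\ge4).\tag{1}$$

A *degree* on a field $K\supset k$ is the negative of a real valuation that is trivial on $k$. The degree of a matrix is the largest degree of its entries. If variables $\epsilon_j$ are assigned real weights, the *weight* of $\sum F_\alpha\epsilon^\alpha\in K[[\epsilon]]$ is the supremum of $\deg F_\alpha+\sum_j\alpha_j\operatorname{wt}(\epsilon_j)$. It is subadditive on products. We write $g^{(r)}$ for the entrywise $r$th power of a matrix or vector.

## III. Tanner codes from covering maps of affine space

### A. The covering

The following covering is a twisted form of Lang's covering [17]. Let $m\ge2$ and $q=r_1\cdots r_m$, where the $r_i\ge1$ are powers of $p$. Indices are read modulo $m$. Put
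$$D_{ii}=1,\qquad D_{ij}=r_{i+1}r_{i+2}\cdots r_j\quad(i<j<i+m),\qquad c_i=2\sum_{j\ne i}D_{ij}.$$
Let $N_1,\dots,N_m$ be $M\times M$ matrices over $\mathbb F_p$ with $N_i^2=0$, and let $u_i(t)=1+tN_i$. Then $u_i(t+t')=u_i(t)u_i(t')$.

Let $s=(s_1,\dots,s_m)$ be coordinates on $\mathbb A^m$ and put $x_i=s_i^q-s_i$. Define $X\to\mathbb A^m$ by the equations
$$v_j=u_j(-x_j)\,v_{j-1}^{(r_j)},\qquad j\in\mathbb Z/m,\tag{2}$$
in column vectors $v_j$ of length $M$. Eliminating all of them except $v=v_0=v_m$ leaves $v^{(q)}=Uv$ with $U\in GL_M(k[s])$. Thus the coordinate ring $A$ of $X$ is étale and free of rank $q^M$ over $k[s]$.

The points of $X$ above $k^m$ are the pairs $(\beta,v)\in k^m\times k^M$. We call them *nodes*. For $P\in X(K)$, a *frame* at $P$ is a solution $(g_j)$ of (2) in matrices $g_j\in GL_M(K)$, with $s=s(P)$.

Over the base line $s=\beta+t\mathbf e_i$, $\beta\in k^m$, we have $x_i=t^q-t$ and $x_j=0$ for $j\ne i$. Substitution shows that
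$$g_j=u_i(t^{D_{ij}})\tag{3}$$
is a frame there. Hence the covering splits over the base line into $q^M$ disjoint *lines of type $i$*,
$$t\mapsto\big(\beta+t\mathbf e_i,\ u_i(t^{D_{im}})v\big),\qquad v\in k^M.\tag{4}$$
For $t\in k$, formula (4) is an action of the additive group of $k$ on the nodes, which we call the $i$th action. Its orbits are the sets of $q$ nodes on the lines of type $i$.

Let $\Omega$ be a set of nodes that is invariant under all $m$ actions. Define the Tanner code
$$T(d_1,\dots,d_m)=\{f:\Omega\to k\ \mid\ f\text{ has degree}\le d_i\text{ in }s_i\text{ on every line of type }i,\ \text{for all } i\}.$$

### B. Taylor expansions

Since $A$ is étale over $k[s]$, a point $P\in X(K)$ lifts uniquely to a homomorphism $A\to K[[\epsilon_1,\dots,\epsilon_m]]$ with $s_j\mapsto s_j(P)+\epsilon_j$. The image of $F\in A$ is its *expansion* at $P$. The next lemma bounds the growth of expansions at a rate independent of $M$, in the spirit of Fontaine's ramification bound [7].

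**Lemma III.1.** *Let $K$ be a field with a degree and let $P\in X(K)$.*

*(a) Suppose that $P$ has a frame with $\deg g_j^{\pm1}\le G_j$, and give $\epsilon_j$ the weight $-2G_j$. Then the expansion of every $F\in A$ has finite weight.*

*(b) If $K$ is algebraically closed and $\deg s_i(P)\le w_i$ with $w_i\ge0$, such a frame exists for $G_j=\frac q{q-1}\sum_iD_{ij}w_i$.*

*Proof.* (a) Note that $G_j\ge0$. Series of finite weight form a ring, so it suffices to treat the entries of $v$. Write the expansion of $v_j$ as $g_jz_j$. Since $x_j$ expands to $x_j+\epsilon_j^q-\epsilon_j$, equation (2) becomes
$$z_j=\big(1-(\epsilon_j^q-\epsilon_j)\,g_j^{-1}N_jg_j\big)z_{j-1}^{(r_j)}.$$
The matrix in parentheses has weight at most $0$ and constant term $1$. Going around the cycle gives $z_m=Wz_m^{(q)}$, where $W$ has the same two properties. The constant term of $z_m$ therefore lies in $k^M$, and induction on the order in $\epsilon$ shows that $z_m$ has weight at most $0$.

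(b) The solutions of $v^{(q)}=Uv$ in $K^M$ form a $k$-space of dimension $M$. A $k$-basis of it is independent over $K$: normalize a shortest relation to have a coefficient $1$, and subtract it from its $q$th power. Taking this basis as the columns of $g_m$ gives a frame.

From (2) we have $r_j\deg g_{j-1}\le\deg g_j+qw_j$, while $r_jG_{j-1}=G_j+qw_j$. Subtracting and going around the cycle gives $q(\deg g_j-G_j)\le\deg g_j-G_j$, so $\deg g_j\le G_j$. The inverses are treated in the same way, using $(g_{j-1}^{-1})^{(r_j)}=g_j^{-1}u_j(-x_j)$. ∎

Apply part (a) to a line $\ell$ of type $i$, with the frame (3), and set $\epsilon_i=0$. Every $F\in A$ then has an *expansion along $\ell$* of the form $\sum F_\alpha(s_i)\epsilon^\alpha$, with polynomial coefficients, and
$$\|F\|_\ell:=\sup_\alpha\Big(\deg F_\alpha-2\sum_{j\ne i}D_{ij}\alpha_j\Big)<\infty.\tag{5}$$

### C. The dimension of the Tanner code

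Counting constraints gives nothing for the degrees that we need. We instead decompose functions into $q$th powers, as in Frobenius proofs of global generation [14].

**Proposition III.2.** *If $c_i\le d_i<q$ for all $i$, then*
$$\dim T(d_1,\dots,d_m)\ge|\Omega|\prod_{i=1}^m\frac{d_i+1-c_i}q.$$

*Proof.* Because $A$ is étale over $k[s]$, every $F\in A$ can be written uniquely as $F=\sum_es^e(F^{[e]})^q$, with $e\in\{0,\dots,q-1\}^m$ and $F^{[e]}\in A$.

Fix a line $\ell$ of type $i$. The expansion of $F$ along $\ell$ has a similar unique decomposition with respect to the monomials $s_i^{e_i}\epsilon^{e'}$ with exponents below $q$. These monomials span the same $k$-space as the $s^e$, and constants are fixed by the $q$th power. So the expansions of the $F^{[e]}$ are $k$-linear combinations of the components of the second decomposition. A term $s_i^n\epsilon^\alpha$ of such a component comes from a term $s_i^{qn+e_i}\epsilon^{q\alpha+e'}$ of $F$. Therefore
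$$\|F^{[e]}\|_\ell-c_i\le(\|F\|_\ell-c_i)/q.$$
After finitely many repetitions, every component has $\|\cdot\|_\ell<c_i+1$ on every line, and thus restricts to a word of $T_0:=T(c_1,\dots,c_m)$.

On the nodes we have $F=\sum_es^eF^{[e]}$ and $s_i^q=s_i$. Every function on $\Omega$ is the restriction of some $F\in A$. Hence
$$k^\Omega=\sum_{e\in\{0,\dots,q-1\}^m}s^eT_0.$$
For a subspace $W\subset k^\Omega$, put $W_j=W+s_iW+\dots+s_i^{j-1}W$. Multiplication by $s_i$ maps $W_j/W_{j-1}$ onto $W_{j+1}/W_j$, so $\dim W_j\ge(j/q)\dim W_q$ for $j\le q$. Apply this to each variable in turn with $j=d_i+1-c_i$. The resulting space is the sum of the $s^eT_0$ with $e_i\le d_i-c_i$, and it lies in $T(d_1,\dots,d_m)$. ∎

### D. The graph of lines

For types $i\ne i'$, consider the $q$-regular bipartite graph whose vertices are the lines of these two types and whose edges are the nodes. We bound its spectrum with the Hodge index theorem, which was applied to graphs of towers in [12]. The theorem implies that the intersection matrix of any finite set of curves on a smooth projective surface has at most one positive eigenvalue [13, Thm. V.1.9].

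**Proposition III.3.** *Every connected component of this graph has second largest eigenvalue at most $2\sqrt q$.*

*Proof.* Fix the other coordinates, and relabel $\beta_i$ as $\beta_i^{D_{im}}$, and likewise for $i'$. This reduces the claim to $m=2$, $(r_1,r_2)=(1,q)$, where $c_1c_2=4q$.

Embed $\mathbb A^2$ in $\mathbb P^1\times\mathbb P^1$. At its point at infinity, a base line of type $i$ is given by $\epsilon=0$ in local coordinates $(\pi,\epsilon)$, where $\pi=1/s_i$. Blow up $c_i$ times at the point at infinity of the successive strict transforms of this line. The last strict transform has self-intersection $-c_i$, and its point at infinity has local coordinates $\pi$ and $\zeta=\epsilon/\pi^{c_i}$. Do this for all $2q$ base lines, call the resulting surface $\Sigma$, and let $\bar X$ be the normalization of $\Sigma$ in $X$.

By (5), the expansions along the $q^M$ lines above the base line take values in $k[[\pi,\zeta]][1/\pi]$. So $X$ splits completely over this ring. Normalization commutes with completion, and hence $\bar X\to\Sigma$ is étale above the whole strict transform.

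It follows that the closures of the lines lie in the smooth locus of $\bar X$ and have self-intersections $-c_i$. They meet only at nodes, and transversally. Resolve the singularities of $\bar X$ without changing its smooth locus [20]. A connected component of the graph, with adjacency matrix $B$, lies on one component of the resolution. Its intersection matrix $B-\operatorname{diag}(c_i)$ is congruent to $B/\sqrt{c_1c_2}-I$. By the Hodge index theorem, $B$ has at most one eigenvalue larger than $2\sqrt q$. ∎

## IV. Codes on curves in the covering

### A. The construction

From now on $r\ge64$ is a prime power, $q=r^h$ with $h\ge7$, and
$$m=4,\qquad(r_1,r_2,r_3,r_4)=(r,r^2,r^2,r^{h-5}),\qquad a=\frac qr,\qquad b=\frac{q-1}{r-1}.$$
For fixed $i$ the numbers $D_{ij}$ are distinct powers of $r$, the largest being $q/r_i$. For fixed $j$ the same holds with largest value $q/r_{j+1}$. Thus
$$c_1\le\frac{2q}{r-1},\qquad c_2,c_3,c_4\le\frac{2a}{r-1},\qquad\sum_iD_{ij}\le\frac a{r-1}\quad(j=1,2,3).\tag{6}$$

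For $L\ge2$, let $S_1$ (resp. $S_2$) be the $L\times L$ matrix with ones in the positions $(j,j+1)$ for odd (resp. even) $j$, and zeros elsewhere. Then $S_1^2=S_2^2=0$. Identify $k^M$ with the space of $L\times L$ matrices, and put
$$N_1v=vS_1,\qquad N_2v=vS_2,\qquad N_3v=S_1v,\qquad N_4v=S_2v.$$
Actions 1 and 2 commute with actions 3 and 4. Let $\Omega$ be the orbit of the node $(0,I)$ under the four actions.

Let $\Gamma$ be the group generated by the matrices $1+tS_1$ and $1+tS_2$, $t\in k$. The alternating products $(1+S_1)(1+S_2)(1+S_1)\cdots$ of lengths $0,\dots,L-1$ have distinct first rows, so $|\Gamma|\ge L$. We have $\Omega\subset k^4\times\Gamma$. Every orbit in $\Omega$ of the pair of actions $\{1,2\}$, or of the pair $\{3,4\}$, projects onto $\Gamma$. Therefore
$$|\Omega|\ge L,\quad\text{and each such orbit has at least }|\Omega|/q^4\text{ nodes}.\tag{7}$$

Let $\operatorname{Tr}(y)=y+y^r+\dots+y^a$. Define a curve $Z\subset\mathbb A^4$ as a tower of norm–trace coverings [10]:
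$$\varphi_i:=\operatorname{Tr}(s_{i+1})-s_i^b=0,\qquad i=1,2,3.$$
Each step is étale of degree $a$ on the affine part, and every affine rational point splits completely in it. Each step is totally ramified at infinity because $b\equiv1\pmod p$. So $Z$ is smooth and absolutely irreducible, with $qa^3$ affine rational points and one place at infinity. The pole order of $s_i$ at this place is
$$w_i=a^{4-i}b^{i-1},\qquad\text{where }1<b/a<64/63.$$

Let $\Omega_j$ be the set of nodes of $\Omega$ with $\varphi_1=\dots=\varphi_{j-1}=0$. Then
$$\Omega_4\subset\Omega_3\subset\Omega_2\subset\Omega_1=\Omega,$$
and $\Omega_4$ consists of the nodes of $\Omega$ above $Z$. Define
$$\mathcal C_d=T(d,a-1,a-1,a-1)\big|_{\Omega_4},\qquad n=|\Omega_4|.$$

For $j=2,3,4$, the set $\Omega_{j-1}$ is a union of lines of type $j$, and each of them meets $\Omega_j$ in exactly $a$ nodes. In particular $n=|\Omega|/r^3$. Given $y\in k^{\Omega_4}$, we extend it by interpolation of degree at most $a-1$, first along type 4 to $\Omega_3$, then along type 3 to $\Omega_2$, and then along type 2 to $\Omega$. This is the hierarchical recovery procedure of [1]. Denote the result by $\tilde y$.

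Each value of $\tilde y$ depends linearly on at most $a^3$ symbols of $y$. If $y$ is the restriction of $f\in T(d,a-1,a-1,a-1)$, then $\tilde y=f$. Thus restriction to $\Omega_4$ is injective on this code, and
$$y\in\mathcal C_d\iff\tilde y\in T(d,a-1,a-1,a-1).\tag{8}$$

### B. Irreducibility of the lifted curve

The nodes of $\Omega$ are joined by lines, so they lie on one connected component $X^0$ of $X$. Let $\nu$ be its degree over $\mathbb A^4$, and let $A^0$ be its coordinate ring, which is a domain. Let $Y$ be the preimage of $Z$ in $X^0$. It is a smooth curve, étale of degree $\nu$ over $Z$. The next proof counts vanishing conditions, as in algebraicity proofs for formal subschemes [3].

**Proposition IV.1.** *The curve $Y$ is irreducible.*

*Proof.* Let $Y'$ be a component of $Y$, of degree $\nu'$ over $Z$. It suffices to show that $\nu'>\nu/2$.

Choose $F_1,\dots,F_\nu\in A^0$ that are independent over $k[s]$. Let $V_\Delta$ be the space of sums $\sum P_jF_j$, where the $P_j\in k[s]$ have degree at most $\Delta$ for the weights $w_i$. As $\Delta\to\infty$,
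$$\dim V_\Delta=\frac{\nu\Delta^4}{24\,w_1w_2w_3w_4}+O(\Delta^3).\tag{9}$$

Let $J\subset A^0$ be the ideal of $Y'$. By Krull's theorem $\bigcap J^j=0$. The module $J^j/J^{j+1}$ is free over the coordinate ring of $Y'$, with basis $\varphi^\alpha$, $|\alpha|=j$. Suppose that $F\in V_\Delta\cap J^j$ has class $\sum F_\alpha\varphi^\alpha$. We bound the poles of the $F_\alpha$.

Fix a place of $Y'$ at infinity. It gives a degree on $k(Y')$ with $\deg s_i=w_i$, which we extend to an algebraic closure. Take $G_i$ as in Lemma III.1(b), and expand at the generic point of $Y'$, setting $\epsilon_4=0$. By that lemma the expansion of $F$ has weight at most $\Delta+C$, where $C$ is independent of $\Delta$ and $F$. Its part of order $j$ is $\sum F_\alpha\lambda^\alpha$, where
$$\lambda_i=\epsilon_{i+1}-s_i^{b-1}\epsilon_i$$
is the linear part of $\varphi_i$.

Put $\kappa_i=(b-1)w_i-2G_i$ for $i=1,2,3$. By (6),
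$$\frac{\kappa_i}{bw_i}\ge1-\frac1b-\frac{2q}{q-1}\cdot\frac{(b/a)^3}{r-1}>0.9.$$
Give $\lambda_i$ the weight $\kappa_i$. From $\epsilon_i=s_i^{1-b}(\epsilon_{i+1}-\lambda_i)$, descending induction shows that $\epsilon_i$, as a linear form in the $\lambda$'s, has weight at most $-2G_i$. Substituting these forms gives
$$\deg F_\alpha\le\Delta+C-\alpha\cdot\kappa.$$

This holds at each of the finitely many places at infinity, with a common $C$. So $F_\alpha=0$ if the right-hand side is negative. Otherwise $F_\alpha$ lies in a fixed Riemann–Roch space of dimension at most $\nu'(\Delta+C-\alpha\cdot\kappa+1)$. Summing over all $\alpha\in\mathbb Z_{\ge0}^3$ gives
$$\dim V_\Delta\le\frac{\nu'\Delta^4}{24\,\kappa_1\kappa_2\kappa_3}+O(\Delta^3).$$
Compare this with (9). Since $w_4=b^3$, we obtain $\nu'/\nu\ge\prod_{i\le3}\kappa_i/(bw_i)>0.9^3>1/2$. ∎

### C. The distance

A word of the Tanner code is defined by local conditions only, and need not be the evaluation of a function with few poles on $Y$. We show that a high Frobenius power of it is such an evaluation, and that the zeros of the word become zeros of high order. This is an explicit version of the Enriques–Severi–Zariski argument [13, Cor. III.7.8].

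**Proposition IV.2.** *Let $0\le d_i<q$ and*
$$\sigma=\frac1{qw_1}\sum_{i=1}^4(d_i+c_i)w_i.$$
*A word $f\in T(d_1,\dots,d_4)$ that does not vanish identically on $\Omega_4$ has at least $(1-\sigma)n$ nonzero values there.*

*Proof.* We may assume that $\sigma<1$. Extend $f$ by zero to all nodes of $X$. On each line $\ell$ of type $i$ it is then given by a polynomial $f_\ell(s_i)$ of degree at most $d_i$. Choose $F\in A$ that equals $f$ on the nodes. Let $(F_j)$ be a basis of $A$ over $k[s]$, and let $(F_j^\vee)$ be the dual basis for the trace form.

For a power $Q$ of $q$, write
$$F^Q=\sum_jP_jF_j,\qquad P_j=\operatorname{Tr}_{A/k[s]}(F^QF_j^\vee).$$
Let $I_Q=(x_1^Q,\dots,x_4^Q)$, and let $\bar P_j$ be the representative of $P_j$ modulo $I_Q$ of degree less than $qQ$ in each variable. We claim that
$$\deg_{s_i}\bar P_j\le Q(d_i+c_i)+C,\tag{10}$$
with $C$ independent of $Q$.

Fix $i$. By the Chinese remainder theorem, $k[s]/(x_l^Q:l\ne i)$ is a product of rings $k[s_i][\epsilon]/(\epsilon_l^Q:l\ne i)$, one for each base line of type $i$. This decomposition preserves the degree in $s_i$. Over each factor, $A$ splits according to the lines $\ell$ above the base line, and the trace is the sum of the expansions along them.

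Along $\ell$, the difference $F-f_\ell$ lies in the ideal generated by $x_i$ and the $\epsilon_l$. Hence $F^Q\equiv f_\ell^Q\pmod{x_i^Q}$ in this factor. By (5), the truncated expansion of $F_j^\vee$ has degree at most $C+Qc_i$ in $s_i$. So $P_j$ is congruent modulo $x_i^Q$ to an element of degree at most $Q(d_i+c_i)+C$. Reduction modulo $x_i^Q$ does not increase this degree, which proves (10).

Put $\Phi=\sum\bar P_jF_j$, so that $\Phi\equiv F^Q\pmod{I_QA}$. At each node $\Phi$ takes the value $f^Q=f$. So $\Phi$ is a nonzero function on the irreducible curve $Y$. At a node of $Y$ where $f=0$, the functions $F^Q$ and $x_l^Q$ vanish to order at least $Q$, and therefore so does $\Phi$. By (10), the polar divisor of $\Phi$ on $Y$ has degree at most $Q\nu qw_1\sigma+O(1)$.

Letting $Q\to\infty$, we find that $f$ vanishes on at most $\sigma\nu qw_1$ of the $\nu qw_1$ nodes of $Y$. The remaining nodes belong to $\Omega_4$, and $\nu qw_1\ge n$. ∎

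The parameters of the code are as follows.

**Proposition IV.3.** *For $c_1\le d<q$, the rate and relative distance of $\mathcal C_d$ satisfy*
$$R(\mathcal C_d)\ge\frac{d+1}q-\frac{8.5}r,\qquad\delta(\mathcal C_d)\ge1-\frac dq-\frac{5.5}r.$$

*Proof.* By Proposition III.2, the injectivity of restriction, and (6),
$$R(\mathcal C_d)\ge\frac{d+1-c_1}q\prod_{i=2}^4\Big(1-\frac{c_i}a\Big)\ge\frac{d+1}q-\frac8{r-1}.$$
In Proposition IV.2 we have
$$\sigma\le\frac dq+\frac2{r-1}+\frac3r\Big(\frac{64}{63}\Big)^3\Big(1+\frac2{r-1}\Big)\le\frac dq+\frac{5.5}r.\qquad∎$$

## V. Local testability

### A. Product codes

The following lemma is a form of the theorem of Polishchuk and Spielman [23]. We include a proof of the version we need.

**Lemma V.1.** *Let $d'+d''\le(1-\eta)q$, where $0<\eta<1$. Let $U,V:k^2\to k$ differ at $\mu q^2$ points. Suppose that $U$ has degree at most $d'$ in $x$ on each row, and $V$ has degree at most $d''$ in $y$ on each column. Then there is a polynomial $W$ of bidegree at most $(d',d'')$ such that the rows where $W\ne U$ and the columns where $W\ne V$ number at most $32\mu q/\eta^2$ in total.*

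*Proof.* The claim is trivial if $\mu>\eta^2/16$. Otherwise put $e=\lfloor q\sqrt\mu\rfloor\le\eta q/4$. Choose a nonzero polynomial $E$ of bidegree at most $(e,e)$ that vanishes wherever $U\ne V$. The function $EU=EV$ is given by a polynomial $P$ of bidegree at most $(d'+\deg_xE,\ d''+\deg_yE)$.

Cancel the greatest common divisor of $P$ and $E$. We get coprime $P',E'$, where $E'$ has exact bidegree $(e_1,e_2)$ and $P'$ has bidegree at most $(d'+e_1,d''+e_2)$. Moreover, $P'=E'U$ as polynomials on all but $e$ rows, and $P'=E'V$ on all but $e$ columns.

Suppose that $E'$ is not constant, and by symmetry let $e_1\ge e_2$. As forms of the stated bidegrees on $\mathbb P^1\times\mathbb P^1$, the polynomials $E'$ and $P'$ have no common component. Their intersection has length
$$e_1(d''+e_2)+e_2(d'+e_1)\le e_1(d'+d''+2e).$$
Each of the at least $q-e$ rows on which $P'=E'U$ contributes at least $e_1$ to this length. So $q\le d'+d''+3e$, a contradiction.

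Thus $W=P'/E'$ is a polynomial that agrees with $U$ on all but $e$ rows and with $V$ on all but $e$ columns. A row where $W\ne U$ contains at least $q-d'-e\ge3\eta q/4$ points with $U\ne W=V$. There are therefore at most $4\mu q/(3\eta)$ such rows. The same bound holds for columns. ∎

### B. The test

Given $y\in k^{\Omega_4}$, choose a line in $\Omega$ uniformly at random, and accept if $\tilde y$ satisfies the degree constraint on it. The analysis follows the local correction method of [5], [21], in the four-partite form of [18].

**Proposition V.2.** *If $d\le q(1-5.5/r)$, this test makes at most $q^4$ queries and has soundness $q^{-7}$ for $\mathcal C_d$.*

*Proof.* The test reads at most $qa^3\le q^4$ symbols, and it accepts codewords by (8). Put $(d_1,d_2,d_3,d_4)=(d,a-1,a-1,a-1)$ and $T=T(d_1,\dots,d_4)$. We show that a function $f\in k^\Omega$ that violates the constraints on $\xi$ lines satisfies
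$$\operatorname{dist}(f,T)\le4q^7\xi.\tag{11}$$
This is enough. There are $4r^3n/q$ lines, $\operatorname{dist}(y,\mathcal C_d)\le\operatorname{dist}(\tilde y,T)$, and $16r^3\le q$. In proving (11) we may assume that $4q^7\xi\le|\Omega|$.

*Local views.* Let $i$ and $j$ denote types from different pairs among $\{1,2\}$ and $\{3,4\}$, and let $i',j'$ be the other members of their pairs. An orbit of the commuting actions $i,j$ is a *plane* of type $ij$. It is a $q\times q$ grid with coordinates $s_i,s_j$. Each line lies in two planes. With $\eta=4/r$ we have $d_i+d_j\le(1-\eta)q$.

Consider four functions $W_{ij}=W_{ji}$ on $\Omega$, where $W_{ij}$ has bidegree at most $(d_i,d_j)$ on each plane of type $ij$. Call a line of type $i$ *bad* if $W_{ij}\ne W_{ij'}$ on it.

Initially set $W_{ij}=f$ on the planes without violated lines, and $W_{ij}=0$ on the at most $2\xi$ other planes. Then at most $4q\xi$ lines are bad. As long as the number of bad lines can be reduced by changing one $W_{ij}$ on one plane of its type, make such a change. This stops after at most $4q\xi$ steps.

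If no bad line remains, the four functions coincide and form a word of $T$. This word differs from $f$ on at most $(2\xi+4q\xi)q^2$ nodes, and (11) follows. It remains to show that no bad line remains.

*Two inequalities.* Let $\chi_i$ be the indicator of the nodes whose line of type $i$ is bad. Let $E_i$ be the operator of averaging over lines of type $i$. It is an orthogonal projection of $\ell^2(\Omega)$, it fixes $\chi_i$, and it commutes with $E_j$.

On a plane of type $ij$, apply Lemma V.1 to $W_{ij'}$ and $W_{i'j}$. At a node where these differ, one of them differs from $W_{i'j'}$, so $\chi_{i'}+\chi_{j'}\ge1$ there. Replacing $W_{ij}$ by the polynomial from the lemma cannot reduce the number of bad lines. With $K=32/\eta^2=2r^2$, this gives the pointwise bound
$$E_iE_j(\chi_i+\chi_j)\le K\,E_iE_j(\chi_{i'}+\chi_{j'}).\tag{12}$$

On a bad line of type $i$, the functions $W_{ij}$ and $W_{ij'}$ differ on at least $\eta q$ nodes. At each such node, two consecutive terms of the sequence $W_{ij},W_{i'j},W_{i'j'},W_{ij'}$ differ. Hence
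$$\eta\chi_i\le E_i(\chi_{i'}+\chi_j+\chi_{j'}).\tag{13}$$

*Expansion.* Each $\chi_l$ is supported on at most $4q^2\xi\le q^{-5}|\Omega|$ nodes. Let $\Pi$ be the operator of averaging over the orbits of the pair $\{i,i'\}$. By (7), $\|\Pi\chi_{i'}\|\le q^{-1/2}\|\chi_{i'}\|$. By Proposition III.3, $\|E_iE_{i'}-\Pi\|\le2q^{-1/2}$.

Put $\gamma=\max_l\|\chi_l\|$ and $\lambda=3q^{-1/2}$. Then
$$\|E_i\chi_{i'}\|=\|E_iE_{i'}\chi_{i'}\|\le\lambda\gamma$$
for every type $i$. Since $E_i\chi_j=E_iE_j\chi_j$, inequality (12) gives $\|E_i\chi_j\|\le2K\lambda\gamma$. Now (13) yields $\eta\gamma\le(1+4K)\lambda\gamma$. But for $r\ge64$,
$$(1+4K)\lambda\le25r^{-3/2}<4/r=\eta.$$
So $\gamma=0$, and no bad line remains. ∎

## VI. Asymptotic parameters

Letting $L\to\infty$, we obtain the main result.

**Theorem VI.1.** *Let $r\ge64$ be a prime power, let $q=r^h$ with $h\ge7$, and let $0<\delta<1-14/r$. There is a family of linear $q$-ary codes of unbounded length, constructible in deterministic polynomial time, with relative distance at least $\delta$ and rate*
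$$R\ge1-\delta-\frac{14}r,\tag{14}$$
*that are locally testable with $q^4$ queries and soundness $q^{-7}$. They exceed the GV bound whenever*
$$H_2(\delta)>\Big(\frac{14}r+\frac1q\Big)\log_2q.\tag{15}$$

*Proof.* Take $d=\lfloor q(1-\delta-5.5/r)\rfloor$. By (6), $d\ge c_1$. Propositions IV.3 and V.2 give the rate, the distance and the test, and (15) follows from (1).

By (7), the length $n=|\Omega|/r^3$ is unbounded and $L=O(n)$. So the orbit $\Omega$ can be listed in time polynomial in $n$. By (8), the checks made by the test form a parity-check matrix of the code. ∎

Take $h=7$, and let $r$ be the least power of two that is at least $\max(64,14/\varepsilon)$. We obtain LTCs with $R+\delta\ge1-\varepsilon$ over an alphabet of size $O(\varepsilon^{-7})$, with $\mathrm{poly}(1/\varepsilon)$ queries. For fixed $\delta$, the GV bound needs an alphabet of size $2^{\Omega(1/\varepsilon)}$ to reach the same gap.

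**Example VI.2.** For $h=7$ we obtain the following values.

| $q$ | (15) holds for $\delta$ in | bound (14) at $\delta=1/2$ | $R_{\rm GV}(1/2)$ |
|---|---|---|---|
| $2^{70}$ | $[0.39,\,0.61]$ | $0.4863$ | $0.4857$ |
| $2^{84}$ | $[0.06,\,0.94]$ | $0.4966$ | $0.4881$ |
| $2^{112}$ | $[0.003,\,0.997]$ | $0.4998$ | $0.4911$ |

The codes can also be decoded almost to half their designed distance, by the method of error-correcting pairs [22].

**Proposition VI.3.** *For $\delta>16/r$, the codes of Theorem VI.1 can be decoded from a fraction $\tau=\delta/2-6/r$ of errors in polynomial time.*

*Proof.* Let $y$ be within distance $\tau n$ of $f\in\mathcal C_d$. Put $t=\lfloor q(\tau+8.5/r)\rfloor$, and let $\mathcal C'$ be the restriction of $T(d+t,2a-2,2a-2,2a-2)$ to $\Omega_4$. It contains all coordinatewise products of words of $\mathcal C_t$ and $\mathcal C_d$. By Proposition IV.2 and (6), its relative distance is at least $1-(d+t)/q-8.5/r>\tau$.

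Since $\dim\mathcal C_t>\tau n$, some nonzero $\Lambda\in\mathcal C_t$ vanishes on the errors and thus satisfies $\Lambda y\in\mathcal C'$. Find any nonzero $\Lambda\in\mathcal C_t$ with $\Lambda y\in\mathcal C'$ by linear algebra. Then $\Lambda(y-f)\in\mathcal C'$ has weight at most $\tau n$, so it is zero. The errors therefore lie among the zeros of $\Lambda$. There are at most $(t/q+5.5/r)n<\delta n$ of these, and erasing them determines $f$. ∎

**Remark VI.4.** The fields in Theorem VI.1 are large and are not prime. For square $q$, codes on optimal towers of curves have gap $1/(\sqrt q-1)$ to the Singleton bound [24], while our gap is of order $q^{-1/7}$. We do not know whether constant-query LTCs can attain that bound.
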